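\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}\newcommand{\Fc}{\mathcal F}\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}\newcommand{\Xc}{\mathcal X}\newcommand{\Y}{\widehat{\mathcal Y}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Lace}{Lace}\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\map}{map}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}\DeclareMathOperator{\colim}{colim}
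\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}

\title{D\'evissage and the Theorem of the Heart without Coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a d\'evissage theorem for dualizable categories whose t-structure is compatible with compactness only up to a shift by $r$. We show that an $n$-unipotent functor out of such a category induces an isomorphism on K-groups in degrees $\geq r-n$, and an equivalence on homotopy K-theory. This answers a question of Efimov, who treated the case $r=0$. As an application to the K-theory of endomorphisms, we show that a ring $R$ of weak global dimension $d$, coherent or not, satisfies $K_j(R)\cong K_j(R[t])$ for $j\geq d$, and we prove the corresponding vanishing of Waldhausen's Nil-terms. These ranges are optimal.
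\end{abstract}

\tableofcontents
\vspace{2em}

Quillen's d\'evissage theorem \cite[Theorem 4]{Qui} is the reason why nilpotent endomorphisms so often contribute nothing to K-theory. Suppose that a ring $R$ satisfies the following two conditions:
\begin{itemize}
\item[(i)] every finitely presented module has finite projective dimension;
\item[(ii)] the finitely presented modules form an abelian category, i.e.\ $R$ is coherent.
\end{itemize}
Then $K_j(R)\cong K_j(R[t])$ for $j\geq 0$. This is due to Quillen for noetherian rings, and to Waldhausen \cite{Wal} and Swan \cite{Swa} in general. Waldhausen also allows coefficients in a bimodule, and deduces Mayer--Vietoris sequences for amalgamated products.

Condition (ii) is fragile. It can be lost on passing to a polynomial ring, and it fails for the group ring of a product of two non-abelian free groups. It is nevertheless present in the higher categorical descendants of d\'evissage, in the form of a t-structure on compact objects. These include Barwick's theorem of the heart \cite{Bar}, the vanishing of $K_{-1}$ proved by Antieau, Gepner and Heller \cite{AGH}, and the d\'evissage theorem of Burklund and Levy \cite{BL}. For work on non-coherent rings under various notions of regularity, see \cite{Bih,Dah,Par}.

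The strongest results in this line are those of Efimov \cite{Efi26}. He determines the exact range of negative degrees in which d\'evissage holds, and he shows that it holds in all degrees for Weibel's homotopy K-theory $KH$. He works with a dualizable category $\Cc$, for which coherence means that the left adjoint $\Y$ of $\colim:\Ind(\Cc)\to\Cc$ is t-exact. The first question in his introduction, motivated by the work of Levy and Sosnilo \cite{LS} on the side of weight structures, asks whether his results generalize when $\Y$ is t-exact only up to a shift. We give this hypothesis a name.

\begin{defi*}
Let $r\geq0$. A \emph{category of defect $\leq r$} is a dualizable stable category $\Cc$ with an accessible t-structure such that:
\begin{itemize}
\item[(i)] $\Cc_{\leq0}$ is closed under filtered colimits, and $\Cc^\heartsuit$ generates $\Cc$ as a localizing subcategory;
\item[(ii)] $\Y$ sends $\Cc_{\leq0}$ into $\Ind(\Cc)_{\leq r}$.
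\end{itemize}
\end{defi*}

A bounded t-structure on a small category gives defect $0$, and the derived category of a ring of weak global dimension $d$ has defect $\leq d$. Extending the terminology of \cite{BL}, we call a functor \emph{$n$-unipotent} if its image generates and it is fully faithful in a range measured by $n$ (Definition \ref{unip}). For a t-exact functor, the latter means that between objects of the heart it is bijective on $\Ext^i$ for $i<n$ and injective on $\Ext^n$. Our main result answers Efimov's question.

\begin{mainthm}\label{A}
Let $\Cc$ be a category of defect $\leq r$, and let $F:\Cc\to\Dc$ be $n$-unipotent, with $n\geq1$.
\begin{itemize}
\item[(i)] The map $K_j(\Cc)\to K_j(\Dc)$ is bijective for $j\geq r-n$ and injective for $j=r-n-1$.
\item[(ii)] The map $KH(\Cc)\to KH(\Dc)$ is an equivalence.
\end{itemize}
\end{mainthm}

The case $r=0$ is Efimov's, and the range in (i) is optimal for every $r$ and $n$. The theorem applies in particular to a strongly continuous t-exact functor between categories of finite defect which is an equivalence on hearts. This is the form that the theorem of the heart takes here, as we do not know whether the derived category of the heart is dualizable when $r>0$.

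Our main application is to nilpotent endomorphisms. Write $\Nil_j(R;M)$ for the reduced K-groups of Waldhausen's exact category of pairs $(P,f)$, where $P$ is finitely generated projective and $f:P\to M\otimes_RP$ is nilpotent. Write $NK_j(R)$ for $K_j(R[t])/K_j(R)$.

\begin{mainthm}\label{B}
Let $R$ be a ring of weak global dimension $\leq d$. Then $NK_j(R)=0$ for $j\geq d$. If $M$ is a bimodule which is flat as a right module, then $\Nil_j(R;M)=0$ for $j\geq \max(d-1,0)$.
\end{mainthm}

For instance, $NK_j(\mathbb Z[G])=0$ for $j>h$ whenever the group $G$ has homological dimension $h$. The Farrell--Jones conjecture predicts this, but we assume nothing further about $G$. Vogel conjectured that Nil-terms vanish in all degrees for a class of non-coherent regular rings containing those of finite weak dimension (see \cite{Bih}), and his preprint \cite{Vog} announces a vanishing theorem in this direction. We make no use of it. Proposition \ref{sharp} shows that the range for $NK$ in Theorem \ref{B} cannot be enlarged.

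\medskip
Our method has a parallel in Saunier's paper \cite{Sau}. He gives up the orthogonality axiom of weight structures and keeps only the existence of decompositions. This is enough to reduce the width of an object one step at a time, and the resulting theorem of the heart applies to the \emph{laced} categories $\Lace(C,M)$ of pairs $(x,f:x\to Mx)$. Our treatment of t-structures is similar. In a Calkin category attached to $\Cc$, objects decompose into two halves which overlap in $r+1$ degrees. These decompositions are not canonical, but they shrink any $K_0$-class into a window of $r$ degrees (Proposition \ref{window}). A laced category then carries this statement about one group to all degrees. Finally, Saunier's theorem of the heart identifies our stable Nil categories with those of Waldhausen.

Several other ingredients are borrowed. The transfer of t-structures along unipotent functors follows \cite{BL}, and the use of lax pullbacks follows Land and Tamme \cite{LT}. Iterated Calkin categories, the tower of Section \ref{lacing} and the doubling induction of Section \ref{kh} all occur in \cite{Efi26} for $r=0$. The reduction of higher K-groups to $K_0$ is in the spirit of \cite{KW}. Proposition \ref{window} is what removes coherence: we use neither Quillen's d\'evissage nor Barwick's theorem.

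\medskip
\textbf{Conventions.} Categories are $\infty$-categories, and $\map$ denotes mapping spectra. Indexing is homological, and we write $x\leq m$ or $x\geq m$ for $x\in\Cc_{\leq m}$ or $x\in\Cc_{\geq m}$. A functor $F$ is \emph{strongly continuous} if it has a colimit-preserving right adjoint $F_*$. Such functors commute with $\Y$, and an object $a$ is compact exactly when $\Y a\to a$ is an equivalence. Small stable categories are denoted $C,D$, are idempotent complete, and are tacitly replaced by $\Ind(C),\Ind(D)$ when we speak of defect or unipotence. K-theory is non-connective, and localizing invariants are extended to dualizable categories as in \cite{Efi24}. For a localizing invariant $E$ we put $Q_E(F)=\cofib E(F)$, and $Q=Q_K$. Thus Theorem \ref{A}(i) says that $\pi_jQ(F)=0$ for $j\geq r-n$.

\section{Categories of finite defect}

\subsection{Generalities on the defect}

Suppose that $\Cc$ satisfies condition (i) of the definition. Then $\colim:\Ind(\Cc)\to\Cc$ is t-exact, so $\Y$ is right t-exact. Since the heart generates, an object which is $\leq-k$ for all $k$ is zero. Hence every object $a$ is the colimit of its truncations $\tau_{\geq-k}a$.

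The objects $a$ with $\Y a\leq r$ form a class which is closed under extensions, desuspensions and filtered colimits, and which contains the compact objects $\leq r$. It is preserved by strongly continuous t-exact functors. In particular, condition (ii) can be tested on the heart.

\begin{lmm}\label{examples}
\begin{itemize}
\item[(i)] A bounded t-structure on $C$ gives $\Ind(C)$ defect $0$. Conversely, in a category of defect $0$, truncations of compact objects are compact.
\item[(ii)] If $R$ has weak global dimension $\leq d$, then $\Perf(R)$ has defect $\leq d$.
\item[(iii)] If $C$ has defect $\leq r$, then $C[t]=C\otimes\Perf(\mathbb S[t])$ has defect $\leq r+1$.
\end{itemize}
\end{lmm}
\begin{proof}
(i) Every object $\leq0$ is a filtered colimit of objects of $C_{\leq0}$, which gives the first claim. In defect $0$ the functor $\Y$ is t-exact. So for $x$ compact we have $\Y\tau_{\leq0}x\simeq\tau_{\leq0}\Y x\simeq\tau_{\leq0}x$.

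(ii) By Lazard's theorem, $\Y a\leq0$ for a flat module $a$. Every module has a flat resolution of length $d$.

(iii) The objects of $\Ind(C[t])$ are objects of $\Ind(C)$ with an endomorphism. We use the t-structure created by the forgetful functor. The free functor $a\mapsto a[t]$ is strongly continuous and t-exact, and every object $a$ is the cofiber of a map $a[t]\to a[t]$.
\end{proof}

\subsection{Unipotent functors}

\begin{defi}\label{unip}
Let $\Cc$ have finite defect and let $n\geq1$. A strongly continuous functor $F:\Cc\to\Dc$ to a dualizable category is \emph{$n$-unipotent} if its image generates $\Dc$ as a localizing subcategory and the functor
$$M_F=\cofib(\id\to F_*F)$$
sends $\Cc_{\leq0}$ into $\Cc_{\leq-n}$.
\end{defi}

The first condition says that $F_*$ is conservative. The second says that
\begin{equation}\label{mapcond}
\cofib\big(\map(z,a)\to\map(Fz,Fa)\big)\leq-n\qquad\text{for all } z\geq0,\ a\leq0.
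\end{equation}
If $F$ is t-exact for some t-structure on $\Dc$, it is enough to check this for $z$ and $a$ in the heart. Indeed, $M_Fa$ is then bounded above, and one takes for $z$ its top homotopy object. This recovers the description given in the introduction.

Given an $n$-unipotent $F$, we always equip $\Dc$ with the t-structure whose connective part is generated by $F(\Cc_{\geq0})$ under colimits and extensions. Thus $y\leq0$ if and only if $F_*y\leq0$.

\begin{lmm}\label{transfer}
Let $\Cc$ have defect $\leq r$ and let $F:\Cc\to\Dc$ be $n$-unipotent.
\begin{itemize}
\item[(i)] $F$ is t-exact, and it kills no non-zero object which is bounded above.
\item[(ii)] $\Dc_{\leq0}$ is generated by $F(\Cc_{\leq0})$ under extensions and filtered colimits.
\item[(iii)] $\Dc$ has defect $\leq r$.
\item[(iv)] Every object of $\Dc_{[0,n-2]}$ is of the form $Fc$ with $c\in\Cc_{[0,n-2]}$.
\end{itemize}
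\end{lmm}
\begin{proof}
(i) If $a\leq0$, then $F_*Fa\leq0$, being an extension of $M_Fa$ by $a$. So $F$ is t-exact. If $Fa=0$ and $a\leq m$, then $a\simeq\Omega M_Fa\leq m-1$. Iterating gives $a=0$.

(ii) For $y\in\Dc$, let $\varepsilon:FF_*y\to y$ be the counit. The map $F_*\varepsilon$ has the unit as a section, so
\begin{equation}\label{counit}
F_*\fib(\varepsilon)\simeq M_FF_*y,\qquad\text{and}\qquad F_*y\to F_*\cofib(\varepsilon)\text{ is null.}
\end{equation}
Suppose $y\leq0$. Put $y_0=y$ and $y_{k+1}=\cofib(FF_*y_k\to y_k)$. By \eqref{counit} we have $y_k\leq0$ for all $k$, since $n\geq1$. Also $F_*\colim y_k=0$, so $\colim y_k=0$. Hence $y$ is the colimit of the objects $\fib(y\to y_k)$, which are iterated extensions of the $FF_*y_i$.

(iii) The subcategory $\Dc_{\leq0}$ is closed under filtered colimits because $F_*$ preserves them, and $F(\Cc^\heartsuit)$ generates $\Dc$. We have $\Y Fa\leq r$ for $a\leq0$, and we conclude by (ii).

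(iv) If $y\in\Dc_{[0,n-2]}$, then $\fib(\varepsilon)\leq-2$ by \eqref{counit}. Hence $y\simeq\tau_{\geq0}FF_*y\simeq F\tau_{\geq0}F_*y$.
\end{proof}

\section{The d\'evissage theorem}

We prove Theorem \ref{A} by moving between degrees. The Calkin construction raises the degree and the defect by one. Lacing lowers the degree by one and raises $n$ by one. Both preserve the inequality $j\geq r-n$, so it will be enough to understand $K_{-1}$.

\subsection{Shrinking objects of the Calkin category}

Let $\Cc$ have defect $\leq r$ and let $F:\Cc\to\Dc$ be $n$-unipotent. Choose an uncountable regular cardinal $\kappa$ such that truncations preserve $\kappa$-compact objects of $\Cc$; there are arbitrarily large such $\kappa$. Let $\Ac\subset\Cc$ consist of the bounded $\kappa$-compact objects, so that $\Ac$ has a bounded t-structure. Let $\Bc\subset\Dc$ be the thick subcategory generated by $F(\Ac)$. The functor $x\mapsto\bigoplus_{\mathbb N}x$ preserves $\Ac$, hence also $\Bc$. So every localizing invariant vanishes on both.

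For $a\in\Cc^\heartsuit$ we have $\Y a\in\Ind(\Cc^\kappa)_{[0,r]}\subset\Ind(\Ac)$. As the heart generates, $\Y$ sends all of $\Cc$ into $\Ind(\Ac)$. As $F(\Cc)$ generates $\Dc$, it also sends $\Dc$ into $\Ind(\Bc)$. We put
$$\overline\Cc=\ker\big(\colim:\Ind(\Ac)\to\Cc\big),\qquad \overline\Dc=\ker\big(\colim:\Ind(\Bc)\to\Dc\big).$$
In both cases the inclusion of the kernel preserves colimits and has the left adjoint $q=\cofib(\Y\colim\to\id)$. Hence $\overline\Cc$ and $\overline\Dc$ are compactly generated by $q(\Ac)$ and $q(\Bc)$.

Since $\colim$ is t-exact, the t-structure of $\Ind(\Ac)$ restricts to $\overline\Cc$. The functor $\Ind(F):\Ind(\Ac)\to\Ind(\Bc)$ commutes with $\Y$ and $\colim$. It therefore restricts to $\overline F:\overline\Cc\to\overline\Dc$, and $\overline Fq\simeq q\Ind(F)$.

\begin{prop}\label{calkin}
\begin{itemize}
\item[(i)] The functor $q:\Ind(\Ac)\to\overline\Cc$ is right t-exact and sends objects $\leq0$ to objects $\leq r+1$. The category $\overline\Cc$ has defect $\leq r+1$.
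\item[(ii)] The functors $\Ind(F):\Ind(\Ac)\to\Ind(\Bc)$ and $\overline F$ are $n$-unipotent.
\item[(iii)] For every localizing invariant $E$, we have $E(\overline F)\simeq\Sigma E(F)$ as arrows.
\item[(iv)] If $c\in\Cc$ is bounded and $Fc$ is compact, then $c$ is compact.
\end{itemize}
\end{prop}
\begin{proof}
(i) The functor $q$ is left adjoint to a t-exact functor, and the bound $r+1$ is read off from its formula. In particular the generators $q(a)$, $a\in\Ac$, are bounded, so the heart generates $\overline\Cc$. An object $z\leq0$ of $\overline\Cc$ is a filtered colimit in $\Ind(\Ac)$ of objects $a_i\in\Ac_{\leq0}$. Then $z\simeq q(z)\simeq\colim q(a_i)$ is a filtered colimit of compact objects $\leq r+1$.

(ii) Both functors preserve compact objects and have generating image. Condition \eqref{mapcond} holds for $z\in\Ac_{\geq0}$ and $a\in\Ac_{\leq0}$. It extends to $\Ind(\Ac)$, because filtered colimits and limits of spectra $\leq-n$ are $\leq-n$. It then restricts to the full subcategory $\overline\Cc$.

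(iii) Apply $E$ to the short exact sequences $\Cc\to\Ind(\Ac)\to\overline\Cc$ and $\Dc\to\Ind(\Bc)\to\overline\Dc$.

(iv) Choose $\kappa$ so that $c\in\Ac$. Then $q(c)$ is bounded, and $\overline Fq(c)\simeq q(Fc)=0$. By Lemma \ref{transfer}(i) we get $q(c)=0$, which says that $c$ is compact.
\end{proof}

The next proposition is our counterpart of the resolution argument of \cite[Section 2.2]{Sau}. We use Thomason's theorem \cite[Theorem 2.1]{Tho}: an object belongs to a dense stable subcategory if and only if its class lies in the image of $K_0$ of that subcategory.

\begin{prop}\label{window}
Suppose that $\Cc$ is compactly generated. Then every element of $K_0(\overline\Dc)$ is, up to sign, the class of a compact object of $\overline\Dc_{[0,r-1]}$.
\end{prop}
\begin{proof}
The category $\Dc$ is compactly generated as well, so $\overline\Dc\simeq\Ind(\Bc/\Dc^\omega)$. Hence the objects $q(b)$, $b\in\Bc$, form a dense stable subcategory of $\overline\Dc^\omega$. Their classes vanish, because $K_0(\Bc)=0$. By Thomason's theorem, every compact object with class zero is of the form $q(b)$.

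By Proposition \ref{calkin}(ii) and Lemma \ref{transfer}(iii), the category $\Ind(\Bc)$ has defect $0$. So its truncations preserve $\Bc$, by Lemma \ref{examples}(i). The formula $\overline Fq\simeq q\Ind(F)$, Proposition \ref{calkin}(i) and Lemma \ref{transfer}(ii) show that $q:\Ind(\Bc)\to\overline\Dc$ is right t-exact and sends objects $\leq0$ to objects $\leq r+1$. Thus for $b\in\Bc$ we have a cofiber sequence of compact objects
\begin{equation}\label{decomp}
q(\tau_{\geq1}b)\to q(b)\to q(\tau_{\leq0}b),\qquad q(\tau_{\geq1}b)\geq1,\quad q(\tau_{\leq0}b)\leq r+1.
\end{equation}

Compact objects of $\overline\Dc$ are bounded, since the generators $\overline Fq(a)$ are. Up to sign, a given class is therefore represented by a compact $y\in\overline\Dc_{[0,m]}$ for some $m$. Suppose that $m\geq r$, and choose an odd $N>r+1$. The object $y\oplus\Sigma^Ny$ has class zero, so it is of the form $q(b)$.

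Put $w=q(\tau_{\leq0}b)$ and $y'=\fib(y\to w)$. The component $\Sigma^Ny\to w$ of the second map in \eqref{decomp} is null, because $w\leq r+1$. Hence $q(\tau_{\geq1}b)\simeq y'\oplus\Sigma^Ny$, and so $y'\geq1$. On the other hand, $y'$ is an extension of $y\leq m$ by $\Omega w\leq r$, so $y'\leq m$. Finally $[w]=0$. Thus $\Omega y'$ is a compact object of $\overline\Dc_{[0,m-1]}$ with class $-[y]$. We repeat this until $m=r-1$.
\end{proof}

\begin{cor}\label{base}
If $\Cc$ is compactly generated and $n\geq r+1$, then $K_{-1}(\Cc)\to K_{-1}(\Dc)$ is surjective.
\end{cor}
\begin{proof}
By Proposition \ref{calkin}(iii), this map is $K_0(\overline F)$. A compact object of $\overline\Dc_{[0,r-1]}$ is of the form $\overline Fc$ with $c$ bounded, by Lemma \ref{transfer}(iv). The object $c$ is compact by Proposition \ref{calkin}(iv), applied to $\overline F$. We conclude by Proposition \ref{window}.
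\end{proof}

\subsection{Lacing a unipotent functor}\label{lacing}

Let $C$ have defect $\leq r$ and let $F:C\to D$ be $n$-unipotent. Write $T=F_*F$ and $M=M_F$. Let $\Xc$ be the category of triples $(x,y,\alpha:Fx\to Fy)$ with $x,y\in C$. It is the laced category of $C\times C$ with coefficients in the bimodule $(x,y)\mapsto(Ty,0)$. Its mapping spectra are
$$\map\big((x,y,\alpha),(x',y',\alpha')\big)=\map(x,x')\times_{\map(Fx,Fy')}\map(y,y').$$
There is a cofiber sequence $v\to\delta\to u$ of functors $C\to\Xc$, where
$$v(x)=(0,x,0),\qquad\delta(x)=(x,x,\id),\qquad u(x)=(x,0,0).$$
The formula for mapping spectra gives
\begin{equation}\label{adj}
u_*v\simeq\Omega T,\qquad u_*\delta\simeq\Omega M,\qquad\delta_*v\simeq\Omega M,\qquad\cofib(\id\to\delta_*\delta)\simeq\Omega M.
\end{equation}

Let $\Nc\subset\Xc$ be the thick subcategory generated by $\delta(C)$, and let $C_1$ be the idempotent completion of $\Xc/\Nc$. The functor $v$ induces $F_1:C\to C_1$. The functor $(x,y,\alpha)\mapsto\cofib(\alpha)$ kills $\Nc$, so it induces $G:C_1\to D$, and $GF_1\simeq F$.

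\begin{prop}\label{lace}
\begin{itemize}
\item[(i)] The functor $\delta:C\to\Nc$ is $(n+1)$-unipotent and has a retraction.
\item[(ii)] We have $Q_E(F_1)\simeq\Sigma Q_E(\delta)$, naturally in the localizing invariant $E$.
\item[(iii)] For $x,y\in C$ there is a map $s:\map(Fx,Fy)\to\map(F_1x,F_1y)$ such that $s\circ F=F_1$ and $G\circ s=\id$ on homotopy groups.
\item[(iv)] The functor $F_1$ is $n$-unipotent, and $G$ is $(2n-1)$-unipotent.
\end{itemize}
\end{prop}
\begin{proof}
(i) The first claim follows from \eqref{adj}. A retraction is given by $(x,y,\alpha)\mapsto x$.

(ii) By additivity, $v$ and $\delta$ give an equivalence $E(C)\oplus E(C)\simeq E(\Xc)$. Dividing the first two terms of the cofiber sequence $E(\Nc)\to E(\Xc)\to E(C_1)$ by $\delta E(C)$ gives a cofiber sequence $Q_E(\delta)\to E(C)\to E(C_1)$. Its second map is $E(F_1)$.

(iii) The boundary map $\partial:\Omega u\to v$ becomes invertible in $C_1$. Under the equivalence $\map(Fx,Fy)\simeq\map(\Omega ux,vy)$, a map $\alpha$ corresponds to the boundary map $\partial_\alpha$ of the extension $vy\to(x,y,\alpha)\to ux$. Put $s(\alpha)=\partial_\alpha\partial^{-1}$. The functor $G$ sends this to $\alpha$. If $\alpha=Ff$, then $\partial_\alpha=v(f)\partial$, so $s(\alpha)=F_1f$.

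(iv) Both functors have generating image. Identify $\Ind(C_1)$ with $\ker\delta_*\subset\Ind(\Xc)$, and let $L$ be the localization functor. Since $Lv\simeq\Omega Lu$, the monad $T_1=F_{1*}F_1$ is $\Sigma u_*Lv$. The map $s$ is induced by $T\simeq\Sigma u_*v\to\Sigma u_*Lv$, and by (iii) it is a section of $T_1\to T$ up to equivalence.

Fix $a\leq0$ in $\Ind(C)$. Put $z_0=va$ and $z_{k+1}=\cofib(\delta\delta_*z_k\to z_k)$. As in \eqref{counit}, the maps $\delta_*z_k\to\delta_*z_{k+1}$ are null, so $Lva\simeq\colim z_k$. Moreover $\delta_*z_{k+1}\simeq M\delta_*z_k$ by \eqref{counit} and \eqref{adj}. Hence $\delta_*z_k\simeq\Omega M^{k+1}a$, and
$$\Sigma u_*\cofib(z_k\to z_{k+1})\simeq\Sigma u_*\delta M^{k+1}a\simeq M^{k+2}a\leq-2n.$$
It follows that $\fib(T_1a\to Ta)\simeq\cofib(Ta\to T_1a)$ is $\leq-2n$.

Now $M_{F_1}a$ is an extension of $Ma$ by this fiber, so $F_1$ is $n$-unipotent. Furthermore $F_{1*}M_GF_1a\simeq\cofib(T_1a\to Ta)\leq1-2n$, which means that $M_GF_1a\leq1-2n$. By Lemma \ref{transfer}(ii), the functor $M_G$ sends all of $\Ind(C_1)_{\leq0}$ to objects $\leq1-2n$.
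\end{proof}

The category $C_1$ has defect $\leq r$, and $G$ is $n$-unipotent because $2n-1\geq n$. So we can apply the construction to $G$ and iterate. This gives a tower $C=C_0\to C_1\to C_2\to\cdots$ over $D$.

\begin{cor}\label{tower}
Let $E$ be a localizing invariant which preserves filtered colimits. There are $(n+1)$-unipotent functors $\delta_i$, with retractions and with sources of defect $\leq r$, such that $Q_E(F)$ is a sequential colimit of finite extensions of the spectra $\Sigma Q_E(\delta_i)$.
\end{cor}
\begin{proof}
By Proposition \ref{lace}(iii), the functor $\colim C_i\to D$ is fully faithful. Its image generates, so it is an equivalence. Hence $Q_E(F)\simeq\colim Q_E(C\to C_i)$. Now apply Proposition \ref{lace}(i) and (ii) to each step.
\end{proof}

\subsection{D\'evissage for K-theory}

\begin{proof}[Proof of Theorem \ref{A}(i)]
We must show that $\pi_jQ(F)=0$ whenever $j\geq r-n$. Passing to $\overline F$ replaces $(j,r)$ by $(j+1,r+1)$, by Proposition \ref{calkin}. So we may assume that $\Cc$ is compactly generated and that $j\geq0$.

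We argue by induction on $j$, for all $r$, $n$ and $F$ at once. By Corollary \ref{tower}, it is enough to show that $\pi_{j-1}Q(\delta)=0$ for every $(n+1)$-unipotent $\delta$ with a retraction and with source of defect $\leq r$. If $j\geq1$, this holds by induction, because $j-1\geq r-(n+1)$. If $j=0$, the retraction identifies $\pi_{-1}Q(\delta)$ with the cokernel of $K_{-1}(\delta)$. In this case $n+1\geq r+1$, so the cokernel vanishes by Corollary \ref{base}.
\end{proof}

\subsection{D\'evissage for homotopy K-theory}\label{kh}

For a localizing invariant $E$, put
$$NE(C)=\fib\big(\ev_0:E(C[t])\to E(C)\big),\qquad JE=\cofib(\ev_1:NE\to E).$$
Polynomially homotopic functors induce maps which agree on homotopy groups after composing with $E\to JE$. The substitution $t\mapsto st$ is a polynomial homotopy from the identity of $NE$ to zero. Hence $\colim_kJ^kK$ is the universal homotopy invariant approximation to $K$, which is $KH$. We write $Q_k=Q_{J^kK}$.

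\begin{lmm}\label{graded}
If $F:C\to D$ is unipotent and has a retraction, then $Q_E(F_1)\to Q_{JE}(F_1)$ is zero on homotopy groups.
\end{lmm}
\begin{proof}
By Proposition \ref{lace}(ii), we may replace $F_1$ by $\delta$. The category $\Xc$ and the functor $\delta$ depend only on $C$ and the pointed bimodule $\id\to T$. The retraction splits $T\simeq\id\oplus M$, so we can write objects of $\Xc$ as $(x,y,\alpha_0,\alpha_1)$, with $\alpha_0:x\to y$ and $\alpha_1:x\to My$.

The functor $\Xc\to\Xc[t]$ sending this object to $(x[t],y[t],\alpha_0,t\alpha_1)$ commutes with $\delta$. So it restricts to $\Nc\to\Nc[t]$. At $t=1$ it is the identity. At $t=0$ it factors through $\delta$, because $\alpha_0$ is invertible on $\Nc$. Hence $E(\Nc)\to Q_{JE}(\delta)$ is zero on homotopy groups. Since $\delta$ has a retraction, $E(\Nc)\to Q_E(\delta)$ is surjective on homotopy groups, and the lemma follows.
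\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(ii)]
By Proposition \ref{calkin} we may work with small categories. By Corollary \ref{tower} we may assume that $n\geq2$. It then suffices to prove the following, for all $m,k\geq0$ and all $r$, $n$, $F$:
\begin{equation}\label{double}
\pi_jQ_k(F)\to\pi_jQ_{k+2^m-1}(F)\ \text{ is zero for }\ j\geq r+2k-2^m(n-1)-1.
\end{equation}

For $m=0$, this says that $Q_k(F)\leq r+2k-n-1$, which for $k=0$ is Theorem \ref{A}(i). The functor $F[t]$ is $n$-unipotent, since $M_{F[t]}$ is computed by $M_F$ on underlying objects, and its source has defect $\leq r+1$. The spectrum $Q_{k+1}(F)$ is an extension of a summand of $\Sigma Q_k(F[t])$ by $Q_k(F)$. So the case $m=0$ follows by induction on $k$.

Assume \eqref{double} for $m$, and put $\ell=2^m-1$. Let $\xi\in\pi_jQ_k(F)$, with $j\geq r+2k-2^{m+1}(n-1)-1$. Consider the cofiber sequence $Q_k(F_1)\to Q_k(F)\to Q_k(G)$. As $G$ is $(2n-1)$-unipotent, the image of $\xi$ dies in $Q_{k+\ell}(G)$. So in $Q_{k+\ell}(F)$, the class $\xi$ comes from an element
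$$\eta\in\pi_jQ_{k+\ell}(F_1)\cong\pi_{j-1}Q_{k+\ell}(\delta).$$
Now apply Proposition \ref{lace} to $\delta$ itself, and write $\delta\simeq G'\delta'$ for the resulting factorization. The functor $G'$ is $(2n+1)$-unipotent, and
$$j-1\geq r+2(k+\ell)-2^m\cdot2n-1.$$
So the image of $\eta$ dies in $Q_{k+2\ell}(G')$, and in $Q_{k+2\ell}(\delta)$ the class $\eta$ comes from $Q_{k+2\ell}(\delta')$. As $\delta$ has a retraction, Lemma \ref{graded} shows that $\eta$ dies in $Q_{k+2\ell+1}(\delta)$. Since $2\ell+1=2^{m+1}-1$, this proves \eqref{double} for $m+1$.
\end{proof}

For rings, we obtain a non-coherent version of \cite[Theorem 1.1]{BL}.

\begin{cor}
Let $R$ be a ring of weak global dimension $\leq d$, and let $R\to A$ be a map of ring spectra. Suppose that its cofiber has Tor-amplitude $\leq-n$ as a right $R$-module, with $n\geq1$. Then $K_j(R)\cong K_j(A)$ for $j\geq d-n$, and $KH(R)\simeq KH(A)$.
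\end{cor}
\begin{proof}
The base change functor is $n$-unipotent, and Lemma \ref{examples}(ii) applies.
\end{proof}

\section{The K-theory of nilpotent endomorphisms}

\subsection{Vanishing of Nil-terms}

Let $M$ be a colimit-preserving endofunctor of $\Ind(C)$. We let $\Nil(C,M)$ be the thick subcategory of $\Lace(C,M)$ generated by the objects $(x,0)$.

\begin{thm}\label{nil}
If $C$ has defect $\leq r$ and $M$ is left t-exact, then $K_j(C)\to K_j(\Nil(C,M))$ is bijective for $j\geq r-1$.
\end{thm}
\begin{proof}
We have $\map((x,0),(y,0))\simeq\map(x,y)\oplus\Omega\map(x,My)$. So the functor $x\mapsto(x,0)$ is $1$-unipotent.
\end{proof}

To compare this with the classical Nil-terms, recall from \cite[Section 2.1]{Sau} that a \emph{heart structure} on a stable category consists of two subcategories closed under extensions. The first is also closed under finite colimits and the second under finite limits. One requires every object to fit into a cofiber sequence $x\to c\to\Sigma y$, with $x$ in the second and $y$ in the first. The \emph{heart} is their intersection, viewed as an exact category. If the structure is bounded, the inclusion of the heart induces an equivalence on connective K-theory \cite[Theorem 3.1]{Sau}.

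\begin{lmm}\label{heart}
Let $R$ be a ring, and let $M$ be a bimodule which is flat as a right module. Then $\Nil(\Perf(R),M\otimes_R-)$ has a bounded heart structure, whose heart is Waldhausen's exact category of nilpotent pairs $(P,f)$.
\end{lmm}
\begin{proof}
Call a laced object $y=(x,f)$ nilpotent if the colimit of $x\to Mx\to M^2x\to\cdots$ vanishes. As $x$ is compact, this means that some $f^N:x\to M^Nx$ is null. Nilpotent objects form a thick subcategory which contains the objects $(x,0)$.

Conversely, let $y$ be nilpotent. It is a compact object of the category of all pairs $(x',f')$ with $x'$ in the derived category of $R$. In that category $f$ is a map $y\to My=(Mx,Mf)$, and its fiber has null structure map. Since $y\simeq\colim\fib(y\to M^Ny)$, the object $y$ lies in the localizing subcategory generated by the $(x',0)$ with $x'$ perfect. Being compact, it lies in the thick subcategory they generate. So our category consists exactly of the nilpotent objects.

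As in \cite[Section 3.2]{Sau}, we take the pairs with $x$ connective and the pairs with $x$ of Tor-amplitude $\leq0$. The closure properties, boundedness and the description of the heart are immediate. To get decompositions, we kill the homotopy groups of an object in degrees $\leq0$ one after another. For this it suffices to show that every connective nilpotent $(x,f)$ receives a $\pi_0$-surjective map from an object of the heart.

Put $H=\pi_0x$ and $H_i=\ker(f^i:H\to M^iH)$, so that $H_0=0$ and $H_N=H$ for some $N$. By flatness, $f(H_i)\subset MH_{i-1}$. Choose a surjection $P_N\to H$ from a finite free module. By descending induction, choose maps $P_{i-1}\to H_{i-1}$ from finite free modules and lifts $g:P_i\to MP_{i-1}$ of $f$, ending with $P_0=0$. Then $(\bigoplus P_i,g)$ is nilpotent. Since $\bigoplus P_i$ is projective, these maps lift to a map of laced objects to $(x,f)$.
\end{proof}

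\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{examples}(ii), Theorem \ref{nil} applies with $r=d$. By Lemma \ref{heart} and Saunier's theorem of the heart, the reduced K-groups of $\Nil(\Perf(R),M\otimes_R-)$ in degrees $j\geq0$ are the groups $\Nil_j(R;M)$. For $M=R$, the fundamental theorem of K-theory identifies the reduced group in any degree $j-1$ with $NK_j(R)$; see \cite[Section V.8]{Wei}.
\end{proof}

\begin{rmq}
The proof uses only that $\Perf(R)$ has defect $\leq d$. Together with Lemma \ref{examples}(iii), it shows that $K_j(R)\cong K_j(R[t_1,\dots,t_p])$ for $j\geq d+p-1$. For regular coherent rings, which have defect $0$, this is the range found in \cite{BL}.
\end{rmq}

\begin{cor}
Let $\Lambda$ be a ring of weak global dimension $e$, and let $H$ be a group of homological dimension $h$. Put $d=e+h$. Then $NK_j(\Lambda H)=0$ for $j\geq d$. For any amalgamated product $G=G_1*_HG_2$, the map
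$$K(\Lambda G_1)\sqcup_{K(\Lambda H)}K(\Lambda G_2)\to K(\Lambda G)$$
is bijective on $\pi_j$ for $j\geq\max(d,1)$.
\end{cor}
\begin{proof}
The ring $\Lambda H$ has weak global dimension $\leq d$, which gives the first claim. By Waldhausen's theorem \cite[Theorem 1]{Wal}, the displayed map is split injective on $\pi_j$ for $j\geq1$, with cokernel $\Nil_{j-1}(\Lambda H\times\Lambda H;M)$. Here $M$ is the off-diagonal bimodule formed by the two bimodules $\Lambda[G_i\smallsetminus H]$, which are free over $\Lambda H$ on both sides.
\end{proof}

\subsection{Optimality of the ranges}

For each $n\geq1$, the sharpness theorem of \cite{Efi26} provides an $n$-unipotent functor $F$ in defect $0$ with $\pi_{-n-1}Q(F)\neq0$. Applying Proposition \ref{calkin} $r$ times gives an $n$-unipotent functor in defect $\leq r$ with $\pi_{r-n-1}Q\neq0$. So the range in Theorem \ref{A}(i) is optimal. To treat Theorem \ref{B}, we turn Efimov's example into a ring.

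\begin{prop}\label{sharp}
For every $d\geq0$ there is a ring $R$ of weak global dimension $\leq d$ with $NK_{d-1}(R)\neq0$.
\end{prop}
\begin{proof}
Passing from $R$ to $R[s^{\pm1}]$ raises the weak dimension by at most one, and $NK_{j-1}(R)$ is a summand of $NK_j(R[s^{\pm1}])$. So we may take $d=0$.

Let $X$ be a projective cuspidal cubic over a field $k$, so that $NK_0(X)\neq0$. The category $\Perf(X)$ is the stable envelope of the exact category $\Vect(X)$ \cite[Sections 2.2 and 2.3]{Sau}. It is thus a Verdier quotient of the stable envelope of the underlying additive category, and the kernel $C$ has a bounded t-structure \cite{Nee,SW}. The additive envelope is a filtered colimit of categories of perfect modules over finite-dimensional algebras, so its $NK_0$ vanishes. Hence $NK_{-1}(C)\neq0$.

\emph{Claim.} Let $C$ be $k$-linear with a bounded t-structure, and let $\xi:z\to\Sigma^iz'$, with $z,z'\in C^\heartsuit$ and $i\geq1$. There is a t-exact functor $C\to C'$ to another such category which kills $\xi$ and is injective on $NK_{-1}$.

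Granting the claim, a transfinite composition gives a category with $NK_{-1}\neq0$ in which all positive Ext-groups between objects of the heart vanish. It is the filtered union of the categories $\Perf(\End(g))$, for $g$ in the heart. Each $\End(g)$ is von Neumann regular, i.e.\ has weak dimension $0$, and one of them has $NK_{-1}\neq0$.

To prove the claim, assume $z\neq0$ and let $p:y\to z$ be the fiber of $\xi$. Then $y\geq0$ and $\pi_0p$ is surjective. Let $C^+$ be the laced category of triples $(U,c,U\otimes y\to c)$, with $U\in\Perf(k)$ and $c\in C$. As $y\geq0$, it has a componentwise bounded t-structure. By additivity, $c\mapsto(0,c,0)$ is bijective on $NK_{-1}$.

Consider the object $W=(k,z,p)$ of the heart. Since $\pi_0p$ is surjective, $\End(W)=k$, and a non-zero map from $W$ to an object of the heart is injective on the first component. Let $\Tc$ consist of the finite extensions of quotients of $W$, and let $\Fc$ consist of the objects of the heart receiving no non-zero map from $W$. By induction on $\dim U$, the pair $(\Tc,\Fc)$ is a torsion pair. Moreover $C^\heartsuit\subset\Fc$.

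Every non-zero map $f:V\to W$ with $V\in\Tc$ is surjective with kernel in $\Tc$. Indeed, let $V_1$ be the first step of a filtration of $V$ by quotients of $W$. If $f$ kills $V_1$, we conclude by induction on the length. Otherwise $W\to V_1\to W$ is invertible, so $f$ is split surjective with kernel $V/V_1$.

Now tilt the t-structure \cite{HRS}, so that the new heart consists of the objects with $\pi_0\in\Fc$, $\pi_{-1}\in\Tc$ and no other homotopy objects. A subobject of $\Omega W$ in the new heart is of the form $\Omega V$, with $V\in\Tc$ and $\ker(V\to W)\in\Fc$. By the previous paragraph, it is $0$ or $\Omega W$. So $\Omega W$ is simple. The thick subcategory $B$ generated by $W$ therefore consists of the objects whose new homotopy objects lie in a Serre subcategory. By \cite[Proposition 2.20]{AGH}, the quotient $C'=C^+/B$ inherits a bounded t-structure, and $C\to C'$ is t-exact.

The boundary map $\Omega(k,0,0)\to(0,z,0)$ has cofiber $W$ and factors through $(0,y,0)$. So $p$ has a section in $C'$, and $\xi$ dies. Finally, the functor $\Perf(k[t])\to B[t]$ given by $W$ is $1$-unipotent, with source of defect $0$. By Theorem \ref{A}(i), $K_{-1}(B[t])=0$. Hence $NK_{-1}(B)=0$, and $NK_{-1}(C^+)\to NK_{-1}(C')$ is injective.
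\end{proof}

\end{document}
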